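# Chai's Tate-linear conjecture and Ax–Schanuel in characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Chai's conjecture that every Tate-linear subvariety of the ordinary locus of $\mathcal A_g$ over $\overline{\mathbb F}_p$ is the reduction of a Shimura subvariety. There is no restriction on $p$, on the boundary, or on the monodromy. We also prove an Ax–Schanuel theorem for Serre–Tate coordinates. Together these give a mod $p$ Ax–Lindemann theorem: the Zariski closure of any formal subtorus of a Serre–Tate torus is special. The Ax–Schanuel argument also proves Ax's theorem on formal subgroups of algebraic groups in characteristic $p$, answering a question of Kowalski.

## 1. Introduction

Fix a prime $p$ and integers $g\ge1$ and $N\ge3$ with $p\nmid N$. Let $\mathcal A$ be the moduli scheme over $\mathbb Z_{(p)}$ of principally polarized abelian varieties of dimension $g$ with a level $N$ structure, symplectic up to a scalar. Put $\mathbb F=\overline{\mathbb F}_p$, and fix embeddings of $\overline{\mathbb Q}$ into $\mathbb C$ and $\mathbb C_p$.

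The *reduction* of a subvariety of $\mathcal A_{\overline{\mathbb Q}}$ is the special fibre of its Zariski closure at the chosen place. An irreducible closed subvariety of $\mathcal A^{\rm ord}_{\mathbb F}$ is *special* if it is a component of the ordinary locus of the reduction of a special (Hodge type) subvariety of $\mathcal A_{\overline{\mathbb Q}}$.

A *formal subvariety* is an integral closed formal subscheme. The *branches* of a variety at a point are the irreducible components of its formal completion there. By Serre–Tate theory, the completion $\mathcal T_x$ of $\mathcal A_{\mathbb F}$ at an ordinary point $x$ is a formal torus. We call an irreducible closed subvariety $X\subset\mathcal A^{\rm ord}_{\mathbb F}$ *Tate-linear* if some branch of $X$ at some point $x$ is a formal subtorus of $\mathcal T_x$.

### Results

**Theorem 1 (Chai's Tate-linear conjecture).** *Every Tate-linear subvariety of $\mathcal A^{\rm ord}_{\mathbb F}$ is special.*

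**Theorem 2 (Ax–Lindemann mod $p$).** *For $x\in\mathcal A^{\rm ord}(\mathbb F)$, the Zariski closure in $\mathcal A^{\rm ord}_{\mathbb F}$ of any formal subtorus of $\mathcal T_x$ is special.*

**Corollary.** *Let $X\subset\mathcal A^{\rm ord}_{\mathbb F}$ be a closed subvariety and let $e\ge1$. The union of the special subvarieties of dimension at least $e$ contained in $X$ is Zariski closed in $X(\mathbb F)$.*

Theorem 2 follows from Theorem 1 and the next result. Write $\langle\mathcal W\rangle$ for the smallest formal subtorus containing a formal subvariety $\mathcal W$. In the next two theorems, $k$ is any algebraically closed field of characteristic $p$.

**Theorem 3 (Ax–Schanuel for Serre–Tate coordinates).** *Let $x\in\mathcal A^{\rm ord}(k)$ and let $\mathcal W\subset\mathcal T_x$ be a formal subvariety. Let $Y$ be its Zariski closure, and let $\mathcal Y$ be a branch of $Y$ at $x$ containing $\mathcal W$. Then*
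$$\dim\langle\mathcal Y\rangle\le\dim Y+\dim\langle\mathcal W\rangle-\dim\mathcal W .$$

**Theorem 4 (Ax's theorem in characteristic $p$).** *Let $G$ be an algebraic group over $k$ and $\mathcal H\subset\widehat G$ a smooth formal subgroup. Let $\mathcal W\subset\mathcal H$ be a formal subvariety with Zariski closure $Y$. Then there is a smooth formal subgroup $\mathcal B\subset\widehat G$ containing $\mathcal H$ and $\widehat Y$ such that*
$$\dim\mathcal B\le\dim Y+\dim\mathcal H-\dim\mathcal W .$$

### Previous work

Ax [Ax] proved Theorem 4 in characteristic $0$. Kowalski [Ko, Question 1.4] asked whether it holds in characteristic $p$; see also the survey [Ko2]. He proved it when the quotient by $\mathcal H$ is a power of a suitable one-dimensional group and the quotient map is a suitable limit of algebraic maps. Theorem 4 includes the case he singled out as missing, the graph of a formal isomorphism between $\mathbb G_m$ and an ordinary elliptic curve. Binyamini, Novikov and Saettone [BNS] recently proved Ax–Schanuel theorems for Hasse–Schmidt foliations and for the Drinfeld $j$-function.

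Noot [No, Theorem 3.7] showed that the branches of the integral model of a Shimura subvariety at an ordinary point are torsion translates of formal subtori. In particular, all branches of a special subvariety of $\mathcal A^{\rm ord}_{\mathbb F}$ are subtori. Moonen [Mo, Theorem 4.5] proved the converse for algebraic subvarieties in characteristic $0$.

Chai [Ch, §7] conjectured Theorem 1 in 2003. He constructed a formal lift of a Tate-linear subvariety, so that the problem is to algebraize this lift, and he studied the Hilbert modular case. The strongest previous results are due to Jiang, who proved the conjecture in these cases:

- inside products of GSpin Shimura varieties [J1];
- in several cases where a characteristic $p$ Mumford–Tate conjecture can be established by group theory [J2];
- for proper Tate-linear subvarieties with unramified $p$-adic monodromy [J2].

Qiu [Qi] studied an Ax–Lindemann principle for formal subschemes, whose conclusion is linearity rather than specialness. For recent work beyond the ordinary locus, see [Gr].

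Jiang's logarithmic Ax–Lindemann conjecture predicts that $\langle\mathcal Y\rangle$ is a branch of a special subvariety for *every* algebraic $Y$. We do not prove this. He shows in [J2] that, for each $Y$, it is equivalent to the characteristic $p$ Mumford–Tate conjecture. By that equivalence, Theorem 1 gives the Mumford–Tate conjecture for the abelian scheme over any Tate-linear subvariety.

### Method

We prove Theorem 1 by a transcendence argument in a single residue disc. Let $T$ be a branch of $X$ that is a subtorus, and let $\widetilde T$ be its lift to characteristic $0$. We play two facts against each other.

1. The $p^n$-torsion points of $\widetilde T$ have height $O(n)$, and they form a Galois-stable set over a *fixed* number field. So a polynomial over $\mathbb Z$ that is highly divisible by $p$ on $\widetilde T$ vanishes at exponentially many torsion points.
2. If a polynomial of degree $D$ restricts to $p^mG$ on $\widetilde T$, then $G\bmod p$ is an *algebraic* function on $X$ of degree $O(D+m)$. If it is nonzero, it cannot vanish to exponentially high order.

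Algebraization by auxiliary polynomials goes back to the Chudnovskys, André and Bost; see [Bo]. The first fact uses Serre's Frobenius torus. The second uses growth conditions on Witt vectors of the kind studied in [DLZ].

For Theorems 3 and 4 we take from [Ko] the use of the fields $K\cap L^{p^n}$. The idea that a constant transverse germ must be a group appears in [Ax], [BCFN] and [BNS].

## 2. Serre–Tate theory

We recall the facts we need from [Ka, Theorems 1.2.1 and 2.1, and §4.1]. Let $x\in\mathcal A^{\rm ord}(k)$, and let $\Lambda_0$ be the $p$-adic Tate module of $A_x(k)$.

**(ST1)** The completion $\widetilde{\mathcal T}_x$ of $\mathcal A_{W(k)}$ at $x$ is the formal torus of symmetric bilinear maps $\tau:\Lambda_0\times\Lambda_0\to\widehat{\mathbb G}_m$. This identification is compatible with automorphisms of $k$. The deformation $A$ with parameter $\tau$ has formal group $\widehat A=\operatorname{Hom}(\Lambda_0,\widehat{\mathbb G}_m)$. With a suitable sign convention,
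$$A[p^\infty]=\bigl(\widehat A\oplus(\Lambda_0\otimes\mathbb Q_p)\bigr)\big/\{(\tau(a,\cdot),a):a\in\Lambda_0\}.\tag{1}$$
A homomorphism lifts to given deformations if and only if it lifts to their $p$-divisible groups. The deformation with $\tau=1$ is the canonical lift $\widetilde A$, to which all endomorphisms of $A_x$ lift.

**(ST2)** The quotient $A/\widehat A[p]$ is the deformation of $A_x^{(p)}$ with parameter $\tau^p$, where the two Tate modules are identified by Frobenius.

A subtorus $T\subset\mathcal T_x$ of dimension $d$ lifts uniquely to a subtorus $\widetilde T\subset\widetilde{\mathcal T}_x$. Write $\mathcal O(\widetilde T)=W(k)[[t_1,\dots,t_d]]$, where the $1+t_i$ form a basis of the characters. The group $\widetilde T[p^n]$ is finite and flat, with étale generic fibre. Therefore, for $G\in\mathcal O(\widetilde T)$ with reduction $\overline G$ mod $p$,
$$G\text{ vanishes at all geometric points of the generic fibre of }\widetilde T[p^n]\ \Longrightarrow\ \overline G\in(t_1^{p^n},\dots,t_d^{p^n}).\tag{2}$$

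**Notation for §§3–5.** Let $X$ be Tate-linear of dimension $d$, with a branch $T\subset\mathcal T_x$ that is a subtorus. The case $d=0$ of Theorem 1 follows from the canonical lift, so assume $d\ge1$.

Choose a finite field $\mathbb F_q$ over which $X$ and $x$ are defined. Since $X$ has finitely many branches at $x$, we may assume that $T$ is stable under $\operatorname{Gal}(\mathbb F/\mathbb F_q)$.

Choose an affine open neighbourhood $\operatorname{Spec}B\subset\mathcal A$ of $x$ whose special fibre is ordinary. Let $y_1,\dots,y_M$ generate $B$ over $\mathbb Z_{(p)}$, and let
$$\rho:B\longrightarrow\mathcal O(\widetilde T)$$
be the restriction map. All implied constants depend only on these data.

## 3. Torsion points

Let $\Sigma_n\subset(\operatorname{Spec}B)(\mathbb C_p)$ be the image of $\widetilde T[p^n](\mathcal O_{\mathbb C_p})$. Write $h$ for the absolute logarithmic Weil height.

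**Proposition 3.1.** *The set $\Sigma_n$ consists of CM points, so it lies in $\mathcal A(\overline{\mathbb Q})$. Moreover:*

*(a) There is a number field $E$ such that every $\Sigma_n$ is stable under $\operatorname{Gal}(\overline{\mathbb Q}/E)$.*

*(b) For all $P\in\Sigma_n$ and all $j$, we have $h(y_j(P))=O(n+1)$.*

*Proof.* By Tate's theorem, $A_x$ has sufficiently many complex multiplications. They lift to $\widetilde A$. So the generic fibre of $\widetilde A$ has CM, and we regard it as an abelian variety over $\overline{\mathbb Q}$.

**Step 1: torsion points as lattices.** By (1), the Tate module of $\widetilde A$ is $\Lambda=\Lambda_1\oplus\Lambda_0$, where $\Lambda_1$ is the Tate module of the formal group. Let $V=V_1\oplus V_0$ be $\Lambda\otimes\mathbb Q_p$.

The rational Tate module of $\widetilde T$ is a subspace
$$U\subset\operatorname{Hom}(V_0,V_1)\subset\operatorname{End}(V).$$
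Since $\widetilde T$ is a subtorus, its integral Tate module is $U_{\mathbb Z}=U\cap\operatorname{End}(\Lambda)$. Its $p^n$-torsion points are thus parametrized by $p^{-n}U_{\mathbb Z}/U_{\mathbb Z}$.

Let $u\in p^{-n}U_{\mathbb Z}$, with associated deformation $A_u$ and moduli point $P_u\in\Sigma_n$. By (1), multiplication by $p^n$ on $A_x$ lifts to an isogeny $A_u\to\widetilde A$ of degree $p^{2gn}$. Dividing by $p^n$ gives a quasi-isogeny that lifts the identity, and so respects polarizations and level structures. Again by (1), it identifies the Tate module of $A_u$ with
$$(1+u)\Lambda\subset V .$$
Thus $P_u$ is the CM point obtained from $\widetilde A$ by replacing the lattice $\Lambda$ with $(1+u)\Lambda$.

**Step 2: Frobenius preserves $U$.** Let $\pi\in\operatorname{End}(\widetilde A)$ lift the $q$-Frobenius endomorphism of $A_x$. It preserves $V_0$ and $V_1$, and it multiplies the Weil pairing by $q$.

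An element $u\in U$ corresponds to the bilinear form $b_u(a,a')=\langle ua,a'\rangle$ on $V_0$. The arithmetic Frobenius in $\operatorname{Gal}(\mathbb F/\mathbb F_q)$ acts on $\Lambda_0$ as $\pi$, and it preserves $T$. So the space of forms $b_u$ is stable under $b\mapsto b(\pi^{-1}\cdot,\pi^{-1}\cdot)$. Since
$$b_{\pi u\pi^{-1}}(a,a')=q\,b_u(\pi^{-1}a,\pi^{-1}a'),$$
we get $\pi U\pi^{-1}=U$.

Let $\mathbf S$ be the Zariski closure of $\pi^{\mathbb Z}$ in $\operatorname{GL}(H_1(\widetilde A(\mathbb C),\mathbb Q))$. The Zariski closure of a set of rational points commutes with extension of the ground field. Hence all of $\mathbf S(\mathbb Q_p)$ preserves $U$ under conjugation.

**Step 3: $\mathbf S$ contains the Mumford–Tate group.** The endomorphism $\pi$ is semisimple. So $\mathbf S(\mathbb C)$ consists of the maps that act on each $\alpha$-eigenspace of $\pi$ by a scalar $s_\alpha$, subject to
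$$\prod s_\alpha^{n_\alpha}=1\quad\text{whenever}\quad\prod\alpha^{n_\alpha}=1\qquad(n_\alpha\in\mathbb Z).$$

Let $v$ be our $p$-adic valuation on $\overline{\mathbb Q}$, normalized by $v(q)=1$. As $A_x$ is ordinary, $g$ eigenvalues of $\pi$ have valuation $0$ and $g$ have valuation $1$. The eigenvalues on $\operatorname{Lie}\widetilde A$ are those of valuation $1$, because $\pi$ is zero on $\operatorname{Lie}A_x$.

Hence the Hodge cocharacter $\mu(z)$ acts on the $\alpha$-eigenspace by $z^{v(\alpha)}$. A relation $\prod\alpha^{n_\alpha}=1$ gives $\sum n_\alpha v(\alpha)=0$, so $\mu$ factors through $\mathbf S_{\mathbb C}$. Since $\mathbf S$ is defined over $\mathbb Q$, it contains the Mumford–Tate group of $\widetilde A$.

**Step 4: proof of (a).** Choose a number field $E$ over which $\widetilde A$, its polarization and its level structure are defined. After enlarging $E$, the group $\operatorname{Gal}(\overline{\mathbb Q}/E)$ acts on $V$ through the $\mathbb Q_p$-points of the Mumford–Tate group. This is classical for CM abelian varieties, and holds in general by [De, 2.9 and 2.11].

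By Steps 2 and 3, conjugation by any $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/E)$ preserves $U$. It also preserves $U_{\mathbb Z}$, because $\sigma\Lambda=\Lambda$. The point $\sigma(P_u)$ corresponds to the lattice
$$\sigma(1+u)\Lambda=(1+\sigma u\sigma^{-1})\Lambda .$$
So $\sigma(P_u)=P_{\sigma u\sigma^{-1}}\in\Sigma_n$.

**Step 5: proof of (b).** By Faltings' isogeny estimate [Fa], the stable Faltings height satisfies
$$h_F(A_u)\le h_F(\widetilde A)+gn\log p .$$
A Weil height $h_{\mathcal A}$ attached to the Baily–Borel embedding satisfies $h_{\mathcal A}=O(1+\max(0,h_F))$; see [Fa], or [Pa] for an explicit comparison. Finally, any regular function $y$ on an open subset of $\mathcal A_{\mathbb Q}$ satisfies $h(y(P))=O(1+h_{\mathcal A}(P))$ on that subset. ∎

## 4. The leading $p$-adic coefficient

Let $R$ be the normalization of the coordinate ring of the $\mathbb F_q$-model of $X\cap\operatorname{Spec}B_{\mathbb F}$. The branches of $X$ at $x$ correspond to the points above $x$ in the normalization. Since the branch $T$ is smooth, $\mathcal O(T)=\mathbb F[[t_1,\dots,t_d]]$ is the completed local ring of $\operatorname{Spec}R_{\mathbb F}$ at a smooth point $x'$. In particular $R\subset\mathcal O(T)$, and $\rho$ mod $p$ takes values in $R$.

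Inside the perfection of $\mathcal O(T)$ we have
$$R^{\rm perf}\cap\mathcal O(T)=R.\tag{3}$$
Indeed, suppose that $a\in\mathcal O(T)$ and $a^p\in R$. The differential of $a^p$ vanishes in the completion at the smooth point $x'$, so it vanishes in $\Omega_{\operatorname{Frac}R}$. Thus $a\in\operatorname{Frac}R$, and $a\in R$ by normality. Iterating gives (3).

Normalizing a projective closure gives a normal projective compactification of $\operatorname{Spec}R$ whose boundary is the support of an ample effective Cartier divisor $\Delta$. For $0\ne a\in R$ put
$$\delta(a)=\min\{r\in\mathbb R_{\ge0}:\operatorname{div}(a)+r\Delta\ge0\},$$
and put $\delta(0)=-\infty$. Extend $\delta$ to $R^{\rm perf}$ by the rule $\delta(a^p)=p\,\delta(a)$. Then $\delta(a+a')\le\max(\delta(a),\delta(a'))$ and $\delta(aa')\le\delta(a)+\delta(a')$.

We will use two standard bounds:
$$\dim_{\mathbb F_q}\{a\in R:\delta(a)\le r\}=O\bigl((r+1)^d\bigr),\tag{4}$$
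$$\operatorname{ord}_{x'}(a)=O(\delta(a)+1)\qquad(0\ne a\in R).\tag{5}$$
The first is the growth of the Hilbert function of $\Delta$. The second holds because the multiplicity of an effective divisor at a smooth point is at most its degree in a fixed projective embedding.

**Proposition 4.1.** *Let $f\in\mathbb Z[y_1,\dots,y_M]$ have degree at most $D$, and suppose that $\rho(f)=p^mG$ with $G\in\mathcal O(\widetilde T)$. Then $\overline G\in R$ and $\delta(\overline G)\le C(D+m)$, where $C$ is independent of $f$, $D$ and $m$.*

*Proof.* **Step 1: the Frobenius lift is overconvergent.** Let $\widehat B$ be the $p$-adic completion of $B$. Dividing the universal abelian scheme $A$ by the multiplicative part of $A[p]$ defines an endomorphism $\phi$ of $\widehat B$ that lifts the absolute Frobenius. We claim that there is a constant $c$ such that
$$\phi(y_j)=y_j^p+\sum_{i\ge1}p^i\,\Phi_{ji}(y_1,\dots,y_M),\qquad\deg\Phi_{ji}\le ci,\tag{6}$$
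for some polynomials $\Phi_{ji}$ over $\mathbb Z_p$.

This is the well-known overconvergence of the canonical subgroup, and we recall the argument. Let $B^\dagger\subset\widehat B$ be the Monsky–Washnitzer weak completion. It consists of the sums $\sum_{i\ge0}p^i\Psi_i(y)$ with $\deg\Psi_i=O(i+1)$. We have $B^\dagger/p=B/p$, and the pair $(B^\dagger,p)$ is henselian [Ét].

The $B$-scheme of finite locally free subgroups of $A[p]$ of order $p^g$ has the section $\ker(\mathrm{Frob})$ over $B/p$. It is étale along this section, because over an Artin local ring the identity component is the unique lift. So the section lifts to $B^\dagger$. The resulting subgroup is isotropic, as can be checked over $\widehat B$.

The quotient by this subgroup defines a map $\operatorname{Spec}B^\dagger\to\mathcal A$. It lands in $\operatorname{Spec}B$, since $p$ lies in the Jacobson radical of $B^\dagger$. Thus $\phi(y_j)-y_j^p\in pB^\dagger$, which is (6).

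**Step 2: passage to Witt vectors.** Let $S$ be a $p$-torsion-free ring with a Frobenius lift $\phi$. There is a ring homomorphism $S\to W(S)$ with ghost components $(s,\phi s,\phi^2s,\dots)$. It induces a homomorphism
$$\theta_S:S\to W\bigl((S/p)^{\rm perf}\bigr).$$
This map is functorial in $(S,\phi)$, lifts the natural map mod $p$, and intertwines $\phi$ with the Witt vector Frobenius $F$.

Give $\mathcal O(\widetilde T)$ the Frobenius lift that is the usual one on $W(\mathbb F)$ and sends $1+t_i$ to $(1+t_i)^p$. By (ST2), the map $\rho:\widehat B\to\mathcal O(\widetilde T)$ commutes with the Frobenius lifts. Let $\theta:\widehat B\to W(R^{\rm perf})$ be induced by $\theta_{\widehat B}$ and $B/p\to R$. Functoriality gives
$$\theta=\theta_{\mathcal O(\widetilde T)}\circ\rho\quad\text{as maps to }W(\mathcal O(T)^{\rm perf}).$$

Write $\theta(f)=\sum_ip^i[a_i]$ with $a_i\in R^{\rm perf}$. Since $\rho(f)=p^mG$, we have $a_i=0$ for $i<m$ and $a_m=\overline G$. By (3), $\overline G\in R$.

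**Step 3: the degree bound.** Choose $b\ge1$ such that the image of each $y_j$ in $R$ has $\delta\le b$. Put $\kappa=cb$ and
$$\mathcal F_r=\Bigl\{\sum_ip^i[a_i]\in W(R^{\rm perf}):\ \delta(a_i)\le r+\kappa i\text{ for all }i\Bigr\}.$$
The $i$-th Teichmüller digit of a sum or difference is a homogeneous expression of degree one in the digits of index at most $i$, with exponents in $\mathbb Z[1/p]_{\ge0}$. So $\mathcal F_r$ is a $p$-adically closed additive subgroup. It follows that
$$\mathbb Z_p\subset\mathcal F_0,\qquad\mathcal F_r\mathcal F_{r'}\subset\mathcal F_{r+r'},\qquad p\mathcal F_r\subset\mathcal F_{r-\kappa},\qquad F^{-1}\mathcal F_{pr}\subset\mathcal F_r .$$

We claim that $w_j=\theta(y_j)$ lies in $\mathcal F_b$ for every $j$. It suffices to show, for each $s\ge1$, that $w_j\equiv w_j'\pmod{p^s}$ for some $w_j'\in\mathcal F_b$. For $s=1$ this is the choice of $b$. If it holds for $s$, then (6) gives
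$$F(w_j)\equiv(w_j')^p+\sum_{i\ge1}p^i\,\Phi_{ji}(w')\pmod{p^{s+1}} .$$
Here $(w_j')^p\in\mathcal F_{pb}$, and $p^i\Phi_{ji}(w')\in p^i\mathcal F_{cib}\subset\mathcal F_0$. So the right side lies in $\mathcal F_{pb}$. Applying $F^{-1}$ gives the statement for $s+1$, and the claim follows.

Therefore $\theta(f)\in\mathcal F_{bD}$, and $\delta(\overline G)=\delta(a_m)\le bD+\kappa m$. ∎

## 5. Proof of Theorem 1

**Proposition 5.1.** *The domain $\rho(B)$ has transcendence degree at most $d$ over $\mathbb Q$.*

*Proof.* Suppose not. After renumbering, $\rho(y_1),\dots,\rho(y_{d+1})$ are algebraically independent over $\mathbb Q$. Let $D$ be a large integer.

**An auxiliary polynomial.** Let $\mathcal P$ be the group of polynomials in $y_1,\dots,y_{d+1}$ over $\mathbb Z$ of degree less than $D$ in each variable. Let $\mathcal P_i$ be the subgroup of those $f$ for which $p^i$ divides $\rho(f)$.

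By Proposition 4.1, the map $f\mapsto p^{-i}\rho(f)\bmod p$ embeds $\mathcal P_i/\mathcal P_{i+1}$ into the set of $a\in R$ with $\delta(a)\le C((d+1)D+i)$. By (4),
$$\log[\mathcal P:\mathcal P_s]=O\bigl(s(D+s)^d\bigr).$$

There are $2^{D^{d+2}}$ elements of $\mathcal P$ with all coefficients in $[0,2^D)$. Take $s=\lceil\varepsilon D^{(d+2)/(d+1)}\rceil$, where $\varepsilon>0$ is a small constant. For large $D$ we have $s\ge D$, and so $[\mathcal P:\mathcal P_s]<2^{D^{d+2}}$. By the pigeonhole principle there is a nonzero $f\in\mathcal P_s$ whose coefficients have absolute value at most $2^D$.

By algebraic independence, $\rho(f)\ne0$. Write $\rho(f)=p^mG$ with $\overline G\ne0$. Then
$$m\ge\varepsilon D^{(d+2)/(d+1)}\ge D.\tag{7}$$

**A torsion point of small order where $f$ is nonzero.** By Proposition 4.1 and (5), the power series $\overline G$ has order $O(m)$. Let $n$ be the least nonnegative integer such that $p^n$ exceeds this order. Then $n=O(\log m)$. By (2), there is a point $P\in\Sigma_n$ with
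$$\beta:=f(P)\ne0 .$$

**The height of $\beta$.** By Proposition 3.1(b),
$$h(\beta)\le\log(D^{d+1}2^D)+D\sum_{j\le d+1}h(y_j(P))=O(D\log m).$$

By Proposition 3.1(a), every conjugate of $\beta$ over $E$ has the form $f(P')$ with $P'\in\Sigma_n$. Since $\rho(f)=p^mG$, each conjugate has $p$-adic absolute value at most $p^{-m}$. The embeddings $E(\beta)\to\mathbb C_p$ that extend the given one on $E$ make up a fraction $1/[E:\mathbb Q]$ of all embeddings. Hence
$$h(\beta)=h(\beta^{-1})\ge\frac{m\log p}{[E:\mathbb Q]} .$$

Combining the two bounds with (7) gives
$$m=O(D\log m)=O\bigl(m^{(d+1)/(d+2)}\log m\bigr).$$
This is false for large $D$, because $m\ge D$. ∎

Now let $\mathcal Z=\operatorname{Spec}\rho(B)$, the Zariski closure of $\widetilde T$ in $\operatorname{Spec}B$. It is integral, flat and of finite type over $\mathbb Z_{(p)}$. By Proposition 5.1, its fibres have dimension at most $d$. The fibre $\mathcal Z_{\mathbb F}$ contains $T$, so it contains $X\cap\operatorname{Spec}B_{\mathbb F}$. The latter has dimension $d$, and is therefore an irreducible component of $\mathcal Z_{\mathbb F}$.

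By (2), no nonzero element of $\rho(B)$ vanishes on all the sets $\Sigma_n$. So these CM points and their Galois conjugates are Zariski dense in $\mathcal Z_{\overline{\mathbb Q}}$. The André–Oort theorem for $\mathcal A_g$ [Ts] says that an irreducible subvariety with a Zariski dense set of CM points is special. Thus the closure in $\mathcal A_{\overline{\mathbb Q}}$ of each component of $\mathcal Z_{\overline{\mathbb Q}}$ is special.

By flatness, $\mathcal Z_{\mathbb F}$ is the union of the reductions of these components. So $X$ is a component of the ordinary locus of the reduction of a special subvariety. This proves Theorem 1. ∎

## 6. The Ax–Schanuel theorems

In this section $k$ is algebraically closed of characteristic $p$. For a smooth formal or algebraic group $Q$, write $Q_n$ for the kernel of the $n$-th power of Frobenius.

**Lemma 6.1.** *Let $S$ be a complete Noetherian local $k$-domain of dimension $w$, with residue field $k$ and fraction field $L$. Then $\bigcap_nL^{p^n}=k$. Moreover, every finite set of generators of the maximal ideal contains $w$ elements that are $p$-independent in $L$.*

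*Proof.* The normalization $S'$ of $S$ is complete, local and Noetherian. A nonzero element of $\bigcap L^{p^n}$ has valuation zero at every height one prime of $S'$. So it lies in $S'$, as do all its $p$-power roots. It therefore lies in $\bigcap_n(k+\mathfrak m_{S'}^{p^n})=k$.

Since $S$ is finite over a power series ring in $w$ variables, $[L:L^p]=p^w$. Generators of the maximal ideal generate $L$ over $L^p$, so they contain a $p$-basis. ∎

For a field $K\supset k$, put $D_n=\operatorname{Spec}(K\otimes_{K^{p^n}}K)$. Then $D_n$ is a closed subscheme of $D_{n+1}$.

**Lemma 6.2.** *Let $k\subset K\subset L$ be fields with $\operatorname{trdeg}_kK=v<\infty$ and $\bigcap L^{p^n}=k$. Assume that $K$ contains $w$ elements that are $p$-independent in $L$. Let $Q$ be a smooth formal group over $k$.*

*For each $n$, let $P_n$ be a right $Q_n$-torsor over $K^{p^n}$ with a point $\xi_n\in P_n(K\cap L^{p^n})$. Define $c_n\in Q_n(D_n)$ by*
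$$\mathrm{pr}_2^*\xi_n=\mathrm{pr}_1^*\xi_n\cdot c_n,$$
*and assume that $c_{n+1}|_{D_n}=c_n$. Then all the $c_n$ factor through a closed formal subgroup scheme $Z\subset Q$ over $k$ with $\dim Z\le v-w$.*

*Proof.* Let $E_n$ be the residue field of $\xi_n$, so that $K^{p^n}\subset E_n\subset K\cap L^{p^n}$. Let $Z_n\subset Q_{n,K}$ be the scheme-theoretic image of $(\mathrm{pr}_1,c_n)$. Compatibility of the $c_n$ gives $Z_n\subset Z_{n+1}$.

Trivializing $P_n$ by $\xi_n$ identifies $Z_n$ with the closed subscheme $\operatorname{Spec}(K\otimes_{K^{p^n}}E_n)$ of $P_{n,K}$. In particular, $Z_n$ is defined over $E_n$, and its cotangent space at the origin is $K\otimes_{E_n}\Omega_{E_n/K^{p^n}}$.

*The cotangent spaces are small.* We have $\dim\Omega_{E_n/k}\le v$. The $p^n$-th powers of the $w$ given elements lie in $K^{p^n}$. They are $p$-independent in $L^{p^n}$, hence also in $E_n$. Therefore
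$$\dim\Omega_{E_n/K^{p^n}}\le v-w.\tag{8}$$

*The union of the $Z_n$ is defined over $k$.* Write $\mathcal O(Q_K)=K[[z_1,\dots,z_r]]$, with maximal ideal $\mathfrak m$, and let $I_n$ be the ideal of $Z_n$. For fixed $j$, the decreasing sequence of finite-dimensional spaces $(I_n+\mathfrak m^j)/\mathfrak m^j$ stabilizes. The smallest field of definition of the limit lies in $E_n\subset L^{p^n}$ for all large $n$, so it is $k$.

These limits are compatible as $j$ varies, and so define a closed formal subscheme $Z\subset Q$ over $k$. Each $Z_n$ lies in $Z_K$, and each infinitesimal neighbourhood of the origin in $Z_K$ lies in some $Z_n$. By (8), $Z$ has embedding dimension at most $v-w$.

*$Z$ is a subgroup.* On the triple tensor product of $K$ over $K^{p^n}$, let $c^{ij}$ be the pullback of $c_n$ by the projection to factors $i$ and $j$. Then
$$(c^{12})^{-1}c^{13}=c^{23}.$$
Regard the triple product as a $K$-scheme through its first factor. The scheme-theoretic image of $(c^{12},c^{13})$ is $Z_n\times_KZ_n$. Since $Z$ is defined over $k$, the map $c^{23}$ factors through $Z$. So $(a,b)\mapsto a^{-1}b$ maps $Z_n\times_KZ_n$ into $Z_K$ for every $n$, and $Z$ is a subgroup. ∎

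### Proof of Theorem 3

Put $v=\dim Y$ and $w=\dim\mathcal W$. Let $L$ and $L'$ be the fraction fields of $\mathcal O(\mathcal W)$ and $\mathcal O(\mathcal Y)$. Let $\mathcal O^h$ be the henselization of the local ring of $\mathcal A_k$ at $x$.

The kernels of $\mathcal O^h\to L'$ and $\mathcal O^h\to L$ are nested primes over the generic point of $Y$. The fibres of a henselization have dimension zero, so these primes coincide. Their residue field $K$ is algebraic over $k(Y)$ and embeds in both $L$ and $L'$. By Lemma 6.1, the fields $K\subset L$ satisfy the hypotheses of Lemma 6.2.

Choose a basis $(e_i)$ of $\Lambda_0$. Over the strictly henselian ring $\mathcal O^h$, the group $A[p^n]$ is an extension of $(\mathbb Z/p^n)^g$ by $\mu_{p^n}^g$. Its fibres over the basis vectors are Kummer torsors. They give classes in $(\mathcal O^h)^\times$ modulo $p^n$-th powers, compatible as $n$ varies. By (1), in the completion these are the classes of the parameters $\tau(e_i,e_j)$.

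So for every character $\chi$ of $\mathcal T_x$ we obtain units $a_n(\chi)\in\mathcal O^h$ with
$$\chi\in a_n(\chi)\cdot\bigl(\mathcal O(\mathcal T_x)^\times\bigr)^{p^n}.\tag{9}$$
Modulo $p^n$-th powers in $\mathcal O^h$, they are multiplicative in $\chi$ and satisfy $a_{n+1}(\chi)\equiv a_n(\chi)$.

Let $Q=\mathcal T_x/\langle\mathcal W\rangle$, and let $\chi_1,\dots,\chi_r$ be a basis of its characters. Let $a_{i,n}\in K$ be the image of $a_n(\chi_i)$. Since $\chi_i$ is trivial on $\mathcal W$, (9) gives $a_{i,n}\in K\cap L^{p^n}$.

Apply Lemma 6.2 to the $\mu_{p^n}^r$-torsors defined by $z_i^{p^n}=a_{i,n}^{p^n}$, with the points $\xi_n=(a_{i,n})_i$. The cocycles $c_n=(a_{i,n}^{-1}\otimes a_{i,n})_i$ are compatible. We obtain a subgroup $Z\subset Q$ of dimension at most $v-w$. The characters of $Q$ that are trivial on $Z$ form a $\mathbb Z_p$-module of rank at least $r-(v-w)$.

For such a character $\chi$ we have $a_n(\chi)\otimes1=1\otimes a_n(\chi)$ on $D_n$. So the image of $a_n(\chi)$ lies in $K^{p^n}$. By (9) and Lemma 6.1,
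$$\chi|_{\mathcal Y}\in\bigcap_n(L')^{p^n}=k,$$
and hence $\chi|_{\mathcal Y}=1$.

The characters trivial on $\mathcal Y$ form a saturated submodule, since $\mathcal Y$ is reduced, and they cut out $\langle\mathcal Y\rangle$. Therefore
$$\operatorname{codim}\langle\mathcal Y\rangle\ge r-(v-w)=\operatorname{codim}\langle\mathcal W\rangle-(v-w).\qquad∎$$

### Proof of Theorem 4

Replace $G$ by the Zariski closure of $\mathcal H$, which is a smooth connected subgroup. The normalizer of $\mathcal H_n$ is a closed subgroup scheme of $G$ containing $\mathcal H$, so it equals $G$. Thus $\mathcal H$ is normal in $\widehat G$. The quotient $Q=\widehat G/\mathcal H$ is a smooth formal group with $Q_n=G_n/\mathcal H_n$.

Let $K=k(Y)$ and $L=\operatorname{Frac}\mathcal O(\mathcal W)$. Let $\xi\in G(K)$ be the generic point of $Y$. The functions on $G/G_n$ are the $p^n$-th powers of functions on $G$, so the image of $\xi$ in $G/G_n$ is defined over $K^{p^n}$. Let $P_n$ be the fibre over this point of the $Q_n$-torsor $G/\mathcal H_n\to G/G_n$. Let $\xi_n\in P_n(K)$ be the image of $\xi$.

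An element of $\mathcal O_{G/\mathcal H_n,1}$ restricts to an $\mathcal H_n$-invariant function on $\mathcal H$, that is, to a $p^n$-th power. Since $\mathcal W\subset\mathcal H$, the point $\xi_n$ is defined over $K\cap L^{p^n}$. The cocycle $c_n$ is the image in $Q$ of $(\mathrm{pr}_1^*\xi)^{-1}\mathrm{pr}_2^*\xi$, so the $c_n$ are compatible.

Lemmas 6.1 and 6.2 now give a subgroup $Z\subset Q$. Its preimage $\mathcal C\subset\widehat G$ satisfies
$$\dim\mathcal C\le\dim\mathcal H+\dim Y-\dim\mathcal W .$$

It remains to show that $\widehat Y\subset\mathcal C$. Put $\mathcal C_n=\mathcal C\cap G_n$. The two pullbacks of $\xi$ to $D_n$ agree in $G/\mathcal C_n$. Hence $\xi$ maps $\mathcal O_{G/\mathcal C_n,1}$ into $K^{p^n}$.

Let $S'$ be the normalization of the ring of any branch of $Y$ at $1$. The maximal ideal of $\mathcal O_{G/\mathcal C_n,1}$ maps to non-units of $S'$ that are $p^n$-th powers, hence into $\mathfrak m_{S'}^{p^n}$. This maximal ideal generates the ideal of $\mathcal C_n$ in $\mathcal O(\widehat G)$, which contains the ideal of $\mathcal C$. So the ideal of $\mathcal C$ maps into $\bigcap_n\mathfrak m_{S'}^{p^n}=0$.

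Since $\widehat Y$ is reduced, it lies in $\mathcal B=\mathcal C_{\rm red}$. As $k$ is perfect, $\mathcal B$ is a smooth formal subgroup, and it contains $\mathcal H$. ∎

## 7. Proofs of Theorem 2 and the Corollary

*Proof of Theorem 2.* Apply Theorem 3 with $\mathcal W$ equal to the given subtorus. Since $\langle\mathcal W\rangle=\mathcal W$, we get $\dim\langle\mathcal Y\rangle\le\dim Y=\dim\mathcal Y$. So $\mathcal Y=\langle\mathcal Y\rangle$, and $Y$ is Tate-linear. By Theorem 1, it is special. ∎

*Proof of the Corollary.* Let $X_n$ be the set of $x\in X(\mathbb F)$ such that $\widehat X_x$ contains a subgroup of $\mathcal T_x$ isomorphic to $\mu_{p^n}^e$. We first show that $X_n$ is closed.

Let $I\to\mathcal A^{\rm ord}_{\mathbb F}$ be a finite étale cover that trivializes the étale quotient of $A[p^n]$. Zariski locally on $I$, the Kummer classes of $A[p^n]$ are represented by units $a_{ij}$. At a closed point $x$, the subgroup $\mathcal T_x[p^n]$ is the fibre through $x$ of the $n$-th power of Frobenius. On this fibre $p^n$-th powers are constant, so (9) gives $\tau(e_i,e_j)=a_{ij}/a_{ij}(x)$ there.

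Consequently, $\mathrm{pr}_1$ and the functions $\mathrm{pr}_2^*a_{ij}/\mathrm{pr}_1^*a_{ij}$ for $i\le j$ define an isomorphism of finite flat $I$-schemes
$$I\times_{I^{(p^n)}}I\ \cong\ I\times\mu_{p^n}^{g(g+1)/2},$$
which gives the Serre–Tate coordinates on each fibre. There are finitely many subgroups $C\cong\mu_{p^n}^e$ of $\mu_{p^n}^{g(g+1)/2}$. For each of them, the condition that $\mathrm{pr}_2$ maps $\{x\}\times C$ into the preimage of $X$ is closed in $x$. Since the cover is finite, $X_n$ is closed.

By König's lemma, $x\in\bigcap_nX_n$ if and only if $\widehat X_x$ contains a subtorus of dimension $e$. In that case Theorem 2 gives a special subvariety of $X$ through $x$ of dimension at least $e$. Conversely, by Noot's theorem, a branch at $x$ of such a special subvariety is a subtorus of dimension at least $e$. So the union in the Corollary is the closed set $\bigcap_nX_n$. ∎
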